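\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=2.9cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title[Aperiodic Flats of Every Dimension]{Aperiodic Flats of Every Dimension\\ and Subgroups of Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

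\begin{abstract}
For every $n\geq 2$ we construct a compact nonpositively curved cube complex which contains an $n$-dimensional flat and whose fundamental group embeds in a hyperbolic group. In particular the group contains no $\Z^2$. All flats of dimension at least two in this complex are aperiodic, with a recurrence time that grows at least linearly.
\end{abstract}

\maketitle

\section{Main Results.}

Let $M$ be a compact connected cube complex of nonpositive curvature and let $i_M$ be its injectivity radius. A \emph{$d$-flat} in $M$ is a local isometry $E:\R^d\to M$. Its \emph{recurrence time} $R_E(l)$ is the infimum of $|u|$ over all $u\in\R^d$ with $|u|>i_M/2$ such that, for some $x_0\in \R^d$,
\[
 d(E(x),E(x+u))<\frac{i_M}{2}\qquad\text{whenever } |x-x_0|\leq l .
\]
A flat with a nonzero period has bounded recurrence time.

For geodesics this quantity was introduced by Schroeder and Weil \cite{SW}. In closed hyperbolic manifolds of large injectivity radius they found geodesics whose recurrence time grows exponentially, at any rate below the entropy. Such geodesics always coexist with closed ones. Whether aperiodic flats must coexist with closed flats is the \emph{flat closing problem}, see \cite[6.B$_3$]{Gromov}. Bangert and Schroeder \cite{BS} proved that an $n$-flat in a closed real analytic manifold of nonpositive curvature forces a subgroup $\Z^n$ of the fundamental group. We show that in a cube complex no flat, however large its dimension, forces even a subgroup $\Z^2$.

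\begin{theorem}\label{MT1}
For every $n\geq2$ there exist a compact connected nonpositively curved cube complex $M$ of dimension $n$ and a constant $c>0$ with the following properties.
\begin{enumerate}
\item $M$ contains an $n$-flat $E_0$, and $R_{E_0}(l)\leq l/c$ for all $l\geq1$.
\item Every flat $E$ in $M$ of dimension at least two satisfies $R_E(l)\geq c\,l$ for all $l\geq 0$.
\end{enumerate}
In particular, $\pi_1(M)$ has no subgroup isomorphic to $\Z^2$.
\end{theorem}

The last assertion can be strengthened considerably.

\begin{theorem}\label{MT2}
The complex $M$ can be chosen such that $\pi_1(M)$ is a subgroup of a Gromov hyperbolic group $\Lambda$. The group $\Lambda$ has a finite classifying space of dimension $n+1$, and the hyperbolic space $\HH^{n+1}$ embeds quasi-isometrically in $\Lambda$.
\end{theorem}

Thus CAT(0) subgroups of hyperbolic groups can have arbitrarily large geometric rank. Moreover, the wedge of $M$ with a $k$-torus, $1\leq k\leq n$, has flats of maximal dimension $n$ and abelian subgroups of maximal rank $k$. Hence the inequality $k\leq n$ given by the flat torus theorem is the only relation between these two numbers.

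\begin{remark}
The closest earlier result is due to Martelli \cite{Martelli}. He constructed a compact locally CAT(0) space of dimension four which contains a flat plane and whose fundamental group lies in a hyperbolic group. His example, like the non-hyperbolic subgroups of finite type in \cite{IMM}, comes from a hyperbolic $5$-manifold fibering over the circle. Products of such examples have larger flats, but their fundamental groups contain $\Z^2$. The approach to flat closing through aperiodic tilings goes back to Gromov and to Kari and Papasoglu \cite{KP}. Positive results for cube complexes are in \cite{SaW}. Our construction is combinatorial and uses neither hyperbolic manifolds nor arithmetic groups. It does not decide the problem for smooth Riemannian metrics.
\end{remark}

\emph{Organization of the paper.} Section 2 introduces self-similar cube complexes and states their existence and their basic properties. Sections 3 and 4 treat their flats and their mapping tori, and deduce the two theorems above. The longer proofs are collected in Section 5.

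\section{Self-Similar Cube Complexes.}

We use the standard theory of CAT(0) cube complexes, in particular the link condition, hyperplanes, medians and the Helly property of convex subcomplexes; see \cite{BH,Sageev}. Diameters refer to the $\ell^1$-metric $d_1$. A set of hyperplanes is \emph{aligned} if there are two points, or equivalently two vertices, which are separated by all of them. A convex subcomplex crossed by an aligned set of $N$ hyperplanes has diameter at least $N$. We write $X'$ for the subdivision of a cube complex $X$ in which every edge is halved, rescaled to have unit edges. The \emph{grid} is the standard cubulation of $\R^n$.

The local geometry of our complexes is governed by the following finite groups.

\begin{lemma}\label{Groups}
Let $A$ be a finite group and let $I=(\Z/2)^n$. There is a finite group $G$, generated by subgroups $A_i\cong A$, $i\in I$, such that the subgroups $G_S=\langle A_i:i\in S\rangle$, $S\subset I$, satisfy the following.
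\begin{enumerate}
\item[(G1)] There is a homomorphism $\rho_S:G\to G_S$ which is the identity on $A_i$ for $i\in S$ and trivial on $A_i$ for $i\notin S$.
\item[(G2)] Let $q\in\{3,4\}$ and let $K_j=G_{S_j}g_j$, $j\in\Z/q$, be cosets with $K_j\cap K_{j+1}\neq\emptyset$ for all $j$. Then $K_{j-1}\cap K_j\cap K_{j+1}\neq\emptyset$ for some $j$.
\end{enumerate}
\end{lemma}

Finite groups without short cycles of cosets were constructed by Januszkiewicz and \'Swi\c{a}tkowski \cite{JS} and by Otto \cite{Otto}. Since we also need (G1), we give a proof, by Otto's method of chains.

By (G1) we have $G_S\cap G_T=G_{S\cap T}$. So a nonempty intersection of cosets of $G_S$ and $G_T$ is a coset of $G_{S\cap T}$. Induction from the case $q=3$ of (G2) then shows that
\begin{equation}\label{Helly}
\text{pairwise intersecting cosets of the groups $G_S$ have a common element.}
\end{equation}

The vertices of a face $f$ of the grid are distinct modulo $2$. They therefore define a subset of $I$ and a subgroup $G_f$. Let $L_f$ be the complex which has a simplex for every pair $(S,G_Sg)$, where $S$ is a proper nonempty face of $f$ and $g\in G_f$, ordered by reverse inclusion. Its vertices are the pairs in which $S$ is a facet of $f$. Two of them are adjacent if and only if their facets are not parallel and their cosets intersect. By the preceding paragraph, $L_f$ is a flag simplicial complex. For fixed $g$, the simplices $(S,G_Sg)$ form a full subcomplex $L_f(g)$, which is an octahedral sphere. If $f$ is a vertex, then $L_f$ is empty.

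Let $X$ be a cube complex with a combinatorial map to the torus $\R^n/2\Z^n$. Then every edge and every hyperplane has a \emph{direction} in $\{1,\dots,n\}$, and crossing hyperplanes have different directions. An edge of direction $i$ is \emph{odd} at its endpoint $x$ if the $i$-th coordinate of $x$ is odd.

\begin{definition}\label{Def}
A \emph{self-similar complex} of dimension $n$ consists of a finite, possibly disconnected, nonpositively curved cube complex $X$ of dimension $n$, a combinatorial map $X\to\R^n/2\Z^n$, and a combinatorial map $\sigma:X'\to X$ lying over the doubling map of the torus. We require the following for some group $G$ as in Lemma \ref{Groups}.
\begin{enumerate}
\item[(S1)] For every vertex $x$ in the image of $\sigma$ the link is a join $\Lk(x)=L_f*K$, where the vertices of $L_f$ are the odd edges at $x$. The points of $\sigma^{-1}(x)$ correspond bijectively to the elements $g\in G_f$, and $\sigma$ maps the link of the point $g$ isomorphically onto $L_f(g)*K$.
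\item[(S2)] Every component of $X$ which is not contained in the image of $\sigma$ has a universal cover of diameter at most $2n$.
\end{enumerate}
\end{definition}

The main work of the paper goes into the following statement.

\begin{theorem}\label{Existence}
Self-similar complexes exist in every dimension $n\geq2$.
\end{theorem}

Fix a self-similar complex $X$. By (S1), $\sigma$ embeds every link as a full subcomplex, so $\sigma$ is a local isometry. Let $Z$ be the universal cover of a component of $X$. The components of the fiber product $Z\times_XX'$ are called the \emph{chambers} of $Z$. Each chamber embeds in $Z$ as a convex subcomplex and is the subdivision of the universal cover of some component of $X$. That cover has chambers of its own. Iterating, we obtain the \emph{chambers of level $k$} in $Z$, where $Z$ itself has level $0$. We regard chambers as the nodes of a rooted tree, so that a chamber of level $k$ has exactly one \emph{ancestor} of each level $j\leq k$.

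\begin{proposition}\label{Chambers}
Let $D=2n^2$ and $k\geq0$. Call an aligned set of hyperplanes of $Z$ \emph{large} if it has more than $2^kD$ elements. Then the chambers of level $k$ have the following properties.
\begin{enumerate}
\item[(C1)] The members of a large set cross at most one common chamber.
\item[(C2)] If all members of a large set cross the chamber $C$ and the hyperplane $H$, then $H$ crosses $C$.
\item[(C3)] If $\cA$ and $\cB$ are large and every member of $\cA$ crosses every member of $\cB$, then some chamber is crossed by all members of $\cA\cup\cB$.
\end{enumerate}
\end{proposition}

\section{Flats.}

Let $\Omega$ be the compact space of combinatorial maps from the grid to $X$ which lie over translations of the torus. Applying $\sigma^k$ to an $n$-cube of $X$ gives such a map on $[0,2^k]^n$. Hence $\Omega\neq\emptyset$ by a diagonal argument. Every $E\in\Omega$ is an $n$-flat: it is injective on links, and the image of a link is full because two edges of the same direction never span a square.

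The formula $(\sigma_*E)(x)=\sigma(E(x/2))$ defines a continuous self-map of $\Omega$. It is surjective on the nonempty set $\bigcap_k\sigma_*^k\Omega$. So there are $n$-flats
\begin{equation}\label{Tower}
E_k\in\Omega,\qquad \sigma_*E_k=E_{k-1},\qquad k\in\Z .
\end{equation}
From now on $M$ denotes the component of $X$ containing $E_0$.

\begin{lemma}\label{FlatChamber}
Let $\Pi\subset Z$ be an isometrically embedded Euclidean plane and let $k\geq0$. Then some chamber of level $k$ is crossed by all hyperplanes which separate points of $\Pi$.
\end{lemma}

\begin{proof}
Such a hyperplane meets $\Pi$ in a line, and hyperplanes of equal direction give parallel lines. Every line in $\Pi$ crosses infinitely many hyperplanes. So there is an infinite family $\cA$ of such hyperplanes, all of one direction. A line parallel to the lines of $\cA$ crosses a second infinite family $\cB$ of hyperplanes of one direction. Every member of $\cA$ crosses every member of $\cB$, and finite subsets of either family are aligned. By (C3) and (C1), one chamber $C$ of level $k$ is crossed by all of $\cA\cup\cB$. Any other hyperplane which separates points of $\Pi$ crosses all of $\cA$ or all of $\cB$, and hence crosses $C$ by (C2).
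\end{proof}

\begin{proof}[Proof of Theorem \ref{MT1}]
Let $X$ be given by Theorem \ref{Existence}, and let $N$ be its number of $n$-cubes. For every $k\geq 0$ the flat $E_0=\sigma_*^kE_k$ consists of blocks of side $2^k$, each of which is the image under $\sigma^k$ of a cube of $X$. Among $N+1$ consecutive blocks two are equal. Hence $R_{E_0}(2^{k-1})\leq2^kN$ for large $k$, which gives (1).

For (2), put $\varepsilon=i_M/2$ and let $u$ and $x_0$ be as in the definition of $R_E(l)$. Restricting $E$ to a plane through $x_0$ and $x_0+u$, we may assume $d=2$. Lift $E$ to an isometric embedding $\tilde E$ into the universal cover $Z$ of $M$. There is a deck transformation $g$ with
\[
 d(\tilde E(x+u),g\tilde E(x))<\varepsilon\qquad\text{for all }|x-x_0|\leq l,
\]
and $g\neq1$ because $|u|>\varepsilon$. A diameter of this disc yields two geodesic segments of length $2l$ with $\varepsilon$-close endpoints, one in $\tilde E(\R^2)$ and one in $g\tilde E(\R^2)$. At least $2l-c_1$ hyperplanes separate the endpoints of both segments, where $c_1$ depends only on $n$ and $\varepsilon$.

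For large $l$ let $k$ be maximal with $2^kD<2l-c_1$, and let $C$ be the chamber given by Lemma \ref{FlatChamber} for $\tilde E(\R^2)$. The hyperplanes just found cross both $C$ and $gC$. Thus $gC=C$ by (C1). Now $C$ is the universal cover of a component of $X$, scaled by $2^k$, and $g$ acts on it as a nontrivial deck transformation. As $C$ is convex, $g$ has the same translation length on $C$ as on $Z$. If $s_0$ is the length of a shortest closed geodesic in $X$, we obtain
\[
 2^ks_0\leq |u|+\varepsilon\leq2|u| .
\]
This proves (2) for large $l$. For bounded $l$ it follows from $R_E\geq\varepsilon$. Finally, by the flat torus theorem \cite[II.7.1]{BH}, a subgroup $\Z^2$ would yield a periodic $2$-flat.
\end{proof}

\section{The Mapping Torus.}

Let $T$ be the component containing $M$ of the mapping torus of $\sigma:X\to X$, and let $\Lambda=\pi_1(T)$. Then $T$ is a finite graph of aspherical spaces with $\pi_1$-injective edge maps. Hence $T$ is aspherical, of dimension $n+1$, and $\pi_1(M)$ embeds in $\Lambda$.

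The universal cover of $T$ is a tree of spaces. Its vertex spaces are universal covers of components of $X$. A lift $\tilde\sigma$ of $\sigma$ maps each vertex space onto a chamber of one adjacent vertex space, its \emph{parent}. The other adjacent vertex spaces correspond bijectively to its own chambers.

We define a graph $\Gamma$. Its vertices are the dyadic points of the vertex spaces, that is, the vertices of their iterated subdivisions. We join two points of the same vertex space if their $d_1$-distance is at most $1$, and we join every point $p$ to $\tilde\sigma(p)$. The action of $\Lambda$ on the connected graph $\Gamma$ is cobounded and metrically proper. Hence $\Gamma$ is quasi-isometric to $\Lambda$.

Choose lifts of the flats \eqref{Tower} which are mapped to each other by $\tilde\sigma$, and let $\Gamma_E\subset\Gamma$ be the subgraph spanned by their dyadic points.

\begin{theorem}\label{Hyperbolic}
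The graph $\Gamma$ is Gromov hyperbolic, and the inclusion of $\Gamma_E$ is a quasi-isometric embedding.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{MT2}]
By Theorem \ref{Hyperbolic} it only remains to identify $\Gamma_E$. Its vertices are the pairs $(k,x)$ with $k\in\Z$ and $x\in\R^n$ dyadic. The vertex $(k,x)$ is joined to $(k-1,2x)$, and to $(k,y)$ if $|x-y|_1\leq1$. Hence $(k,x)\mapsto(2^kx,2^k)$ is a quasi-isometry from $\Gamma_E$ to the upper half-space $\HH^{n+1}$.
\end{proof}

\section{Proofs}

\subsection{Proof of Lemma \ref{Groups}.}
For $S\subset I$ let $F_S$ be the free product of copies $A_i$ of $A$, $i\in S$. By induction on $|J|$, $J\subset I$, we construct finite quotients $G_J$ of $F_J$ such that, for all $S\subset J$, the inclusion $F_S\to F_J$ and the retraction $F_J\to F_S$ descend to the quotients. Then $G=G_I$ contains every $G_S$ as a retract and satisfies (G1).

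For $|J|\leq1$ let $G_J=F_J$. Let $|J|\geq2$. A \emph{$J$-chain} is made from at most four \emph{pieces} $K_1,\dots,K_q$, where $K_j$ is a free transitive $G_{S_j}$-set and $S_j\subsetneq J$. For $j<q$, one $G_{S_j\cap S_{j+1}}$-orbit in $K_j$ is identified equivariantly with one in $K_{j+1}$. We require that the two gluing orbits in each inner piece are disjoint. The group $A_i$ acts on the union of the pieces with $i\in S_j$, and we let it fix all other points. So $F_J$ acts on the chain. Let $G_J$ be the image of $F_J$ in the permutation group of the disjoint union of the finitely many $J$-chains.

The retractions descend, because every $G_S$ with $S\subsetneq J$ is a chain with one piece. For the inclusions, let $O$ be an $F_S$-orbit in a $J$-chain. We must show that $F_S$ acts on $O$ through $G_S$, and we may assume $|S|\geq2$. If $O$ meets a piece $K_j$ with $S\subset S_j$, then $O\subset K_j$ and the claim holds by induction. Otherwise $O$ is a union of $G_{S\cap S_j}$-orbits in pieces $K_j$ with $S\cap S_j\subsetneq S$. By (G1) for $G_{S_j}$, such an orbit meets $K_j\cap K_{j\pm1}$ in at most one $G_{S\cap S_j\cap S_{j\pm1}}$-orbit. So it is attached to at most one orbit in each neighboring piece. Hence $O$ is an $S$-chain, and the claim holds by the definition of $G_S$.

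Suppose that cosets $K_1,\dots,K_q$ violate (G2). Then no $K_j$ equals $G$. Disjoint copies of them, glued along $K_j\cap K_{j+1}$ for $1\leq j<q$, form an $I$-chain. Choose $x_j\in K_j\cap K_{j+1}$ with $x_0=x_q$. The element $x_jx_{j-1}^{-1}\in G_{S_j}$ moves the copy of $x_{j-1}$ in the $j$-th piece to the copy of $x_j$. The product of these elements is $1$, but it moves a point of the first piece to a point of the last piece. These pieces are disjoint since $q\geq3$, a contradiction. \qed

\subsection{Proof of Theorem \ref{Existence}.}
Each cube will carry a fixed number of registers. After a subdivision, the small cubes around an old vertex forget one register, and the groups $G_f$ control how the resulting identifications meet. Gluing copies of a space according to cosets is the basic construction of Davis \cite{Davis}. The freed register is then used to store a description of the surroundings of the old vertex. This allows one finite complex to reproduce itself, in the spirit of the self-simulating tile sets of Durand, Romashchenko and Shen \cite{DRS}.

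In this subsection a \emph{cube} is $n$-dimensional. The \emph{brick} of $v\in\Z^n$ is $B(v)=2v+[-1,1]^n$. If $v$ is a vertex of a cube $c$ of the grid, then $c_v=2c\cap B(v)$ is again a cube of the grid. For a face $\phi$ of the grid, let $f(\phi)$ be the smallest face $f$ with $\phi\subset2f$. Let $S(\phi)$ be the face of $f(\phi)$ spanned by the vertices $v$ with $\phi\subset B(v)$. Looking at each coordinate, one sees that the cubes containing $\phi$ are the $c_v$ with $c\supset f(\phi)$ and $v$ a vertex of $S(\phi)$, and that
\begin{equation}\label{Codim}
\codim\phi=\codim f(\phi)+\dim S(\phi).
\end{equation}
If $\phi\subset\psi$, then $f(\phi)\subset f(\psi)$ and $S(\phi)\supset S(\psi)$.

\medskip\noindent\emph{Step 1: Plans.}
Let $b=n(2^n+3^n)$ and $m=9^n(b+2)$. The numbers $1,\dots,m$ are called \emph{addresses}. A \emph{plan} assigns to every cube $c$ of the grid an address $\beta(c)$, its \emph{pointer}, and to every face $f$ a formal expression $\tau(f)$, its \emph{type}. The addresses occurring in $\tau(f)$ are \emph{frozen} at $f$.

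We define plans $P_0,P_1,\dots$ in which at most $(2^n+3^n)\codim f\leq b$ addresses are frozen at each face $f$. In $P_0$ all pointers equal $1$ and all types are empty. Given $P_k$, we choose an address $\alpha(u)$ for every $u\in\Z^n$, treating the residue classes modulo $4$ in a fixed order. Namely, $\alpha(u)$ is the least address which, within the box $u+[-2,2]^n$,
\begin{equation}\label{Choice}
\text{is frozen at no face, is the pointer of no cube, and has not yet been chosen.}
\end{equation}
This excludes at most $9^nb+4^n+5^n<m$ addresses. In $P_{k+1}$ the cube $c_v$ gets the pointer $\alpha(v)$. A face $\phi$, with $f=f(\phi)$ and $S=S(\phi)$, gets the type $\tau(f)$ if $S$ is a vertex. Otherwise it gets the type $(\tau(f),\pi)$. Here $\pi$ records the position of $\phi$ modulo $8$ and, indexed by their relative positions,
\[
 \text{the addresses $\alpha(u)$ for $u\in S-\{0,1\}^n$, and the pointers $\beta(c)$ for $c\supset f$.}
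\]
By \eqref{Codim} the bound on frozen addresses persists, and types are nested to depth at most $n$. Hence only finitely many types occur in all plans together.

The \emph{header} $H_k(v)$ consists of the class of $v$ modulo $4$ and the restriction of $P_k$ to $v+[-r,r]^n$, translated to the origin, where $r=4^{n+2}$. The set $Q$ of all headers $H_k(v)$, $k\geq0$, $v\in\Z^n$, is finite. The address $\alpha(u)$ depends only on $u$ modulo $4$ and on the plan within sup-distance $2\cdot4^n$ of $u$. Since $r/2+2+2\cdot4^n\leq r$, there are well-defined maps
\[
 \theta_\delta:Q\to Q,\qquad\theta_\delta(H_k(v))=H_{k+1}(2v+\delta),\qquad\delta\in\{-1,0,1\}^n .
\]
Observe that
\begin{equation}\label{Compose}
\theta_\delta\circ\theta_\eta\ \text{ depends only on }2\eta+\delta .
\end{equation}

\medskip\noindent\emph{Step 2: States.}
No group has been used so far. We now give $Q$ the structure of a cyclic group, call this group $A$, and take $G$ from Lemma \ref{Groups}. A \emph{state} is an element $w=(a,z)$ of $W=A^m\times G^m$.

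Fix the plan $P_k$. Let $o(c)$ be the vertex of the cube $c$ which lies in $2\Z^n$. For a vertex $v$ of $c$ put
\[
 h_{c,v}(w)=\theta_{v-o(c)}(a_{\beta(c)})\in Q .
\]
Write $A_v$ for the subgroup $A_{v\bmod2}$ of $G$. We let $t\in A_v$ act on $W$ by multiplying the entries
\[
 a_{\alpha(v)}\qquad\text{and}\qquad z_{\alpha(u)},\quad u\in v-\{0,1\}^n,
\]
by $t$ from the left.

For a face $f$, the addresses $\alpha(u)$, $u\in f-\{0,1\}^n$, are distinct by \eqref{Choice}. Hence the actions of the vertices of $f$ generate an action of $G_f$ on $W$. Indeed, on each entry it is left multiplication through one of the retractions in (G1). On the entry $z_{\alpha(u)}$, where $u$ is the least vertex of $f$, this action is free. By \eqref{Choice}, it changes no entry whose address is frozen at a face meeting $f$ or is the pointer of a cube meeting $f$.

Define $\sigma_{c,v}:W\to W$ as follows. First apply the element of $A_v$ which turns the entry $a_{\alpha(v)}$ into $1$. Then replace this entry by $h_{c,v}(w)$. The fibers of $\sigma_{c,v}$ are the $A_v$-orbits. Its image consists of the states with
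\[
 a_{\alpha(v)}=h_{c,v}(w).
\]
For these states we call the pair $(c_v,w)$ \emph{valid}.

\medskip\noindent\emph{Step 3: Complexes over the plans.}
For every plan $P_k$ and every face $f$ we define a relation $\sim_f$ on the pairs $(c,w)$, where $c\supset f$ is a cube and $w\in W$. For $P_0$ it is equality. For $P_{k+1}$ and a face $\phi$ with $f=f(\phi)$ and $S=S(\phi)$, we let $(c_v,w)\sim_\phi(c'_{v'},w')$ if one of the following holds, where $\sim_f$ refers to $P_k$:
\begin{enumerate}
\item[(a)] $v=v'$ and $(c,w)\sim_f(c',w')$;
\item[(b)] $w=\sigma_{c,v}(\bar w)$ and $w'=\sigma_{c',v'}(\bar w')$, where $(c,g\bar w)\sim_f(c',\bar w')$ for some $g\in G_S$.
\end{enumerate}
Let $Y_k$ be the complex with one copy of $c$ for every pair $(c,w)$, in which two cubes are glued along $f$ if they are related by $\sim_f$.

\begin{lemma}\label{Induction}
The following holds for every plan $P_k$.
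\begin{enumerate}
\item Each $\sim_f$ is an equivalence relation. It is equality if $f$ is a cube, and $\sim_{f'}$ implies $\sim_f$ if $f\subset f'$.
\item Up to translation, $\sim_f$ is determined by the directions of $f$ and by $\tau(f)$, independently of $k$. It requires equality of the entries at all addresses not frozen at $f$, together with a condition on the two cubes and the frozen entries.
\item If $(c,w)\sim_v(c',w')$ for a vertex $v$, then $h_{c,v}(w)=h_{c',v}(w')$.
\item $Y_k$ is a nonpositively curved cube complex.
\end{enumerate}
\end{lemma}

\begin{proof}
This is clear for $k=0$. Assume it for $P_k$, and let $\phi$, $f$, $S$ be as above. By (2) and Step 2, the group $G_S$ preserves $\sim_f$. So (b) is an equivalence relation on the valid pairs, whose classes correspond to the $G_S$-orbits of $\sim_f$-classes. By (2) and (3), relation (a) preserves validity. For valid pairs (a) implies (b), as one sees by resetting the entry $a_{\alpha(v)}$ of both states to $1$. Thus $\sim_\phi$ is given by (b) on the valid pairs and by (a) on the others. Conversely, if $S=\{v\}$, then (b) implies (a), because $\sigma_{c,v}$ and $\sigma_{c',v}$ make the same changes to related states, at addresses not frozen at $f$. In this case $\sim_\phi$ is therefore a translate of $\sim_f$. Now (1) follows.

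If $S$ is not a vertex, then $\sim_\phi$ is computed from $\sim_f$ and $\pi$. Apart from $\sim_f$, the computation only reads or changes entries whose addresses occur in $\pi$. This gives (2).

For (3), let $\phi=p$ be a vertex, so that $S=f$. The function in question for $P_{k+1}$ is $h_{c_v,p}(w)=\theta_{p-2v}(a_{\alpha(v)})$, which is preserved by (a). If $w=\sigma_{c,v}(\bar w)$, it equals $\theta_{p-2v}(h_{c,v}(\bar w))$. By \eqref{Compose} this expression is the same for all vertices $v$ of $f$. It is invariant under $G_f$ and, by (3) for $P_k$, under $\sim_f$.

For (4), note that $Y_{k+1}$ is the disjoint union of its valid and its invalid part. By (a), every component of the invalid part is a copy of the closed star in $Y_k'$ of a vertex of $Y_k$. Such a star is the cubical cone on a flag complex. It is CAT(0) and has diameter at most $2n$.

A vertex $x$ of the valid part, lying over the center of $2f$, is an orbit $G_fy$, where $y$ is a cell of $Y_k$ over $f$. The group $G_f$ acts freely on these cells, since it acts freely on an entry which is not frozen. The faces of the grid containing the center of $2f$ correspond to the pairs of faces $S\subset f\subset f'$. The valid cells over such a face are the $G_S$-orbits of cells of $Y_k$ over $f'$. By freeness, those containing $x$ are uniquely of the form $G_Sg\,y'$, where $G_Sg$ is a coset in $G_f$ and $y'$ is a cell over $f'$ containing $y$. Hence
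\begin{equation}\label{Link}
 \Lk(x)=L_f*\Lk(y),
\end{equation}
which is a flag complex.
\end{proof}

The maps $\sigma_{c,v}$ combine to a combinatorial map from $Y_k'$ onto the valid part of $Y_{k+1}$. In the notation of \eqref{Link}, the preimages of $x$ are the centers of the cells $gy$, $g\in G_f$, and the link of the center of $gy$ is mapped isomorphically onto $L_f(g)*\Lk(y)$.

\medskip\noindent\emph{Step 4: The finite complex.}
Call a cube $(c,w)$ of $Y_k$ \emph{honest at} its vertex $v$ if $h_{c,v}(w)=H_k(v)$. By Lemma \ref{Induction}(3) this is a property of the corresponding vertex of $Y_k$. If $(c,w)$ has an honest vertex, its \emph{tile} is a unit cube labelled with the state $w$ and, at each corner $u$, with the header $h_{c,u}(w)$. Tiles are considered up to translation, so there are finitely many. A tile is determined by its state and the header at one given corner, since this header determines $o(c)$ and $\beta(c)$.

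\begin{lemma}\label{Honest}
Every tile is the tile of a cube $(c_v,w)$ of some $Y_{j+1}$ with $a_{\alpha(v)}=H_j(v)$. Such a cube is honest at all its vertices.
\end{lemma}

\begin{proof}
The second assertion is the definition of $\theta_\delta$. Let $(\bar c,w)$ be a cube of $Y_k$ which is honest at $u$. The entry of $a$ at the pointer of $\bar c$ is a header $H_j(v)$. Let $c_v$ be the translate of $\bar c$ under the translation taking $o(\bar c)$ to $2v$. The headers of $P_{j+1}$ at the vertices of $c_v$ are then those of the given tile. One of them is $H_k(u)$. Hence the pointer $\alpha(v)$ of $c_v$ equals the pointer of $\bar c$, and $(c_v,w)$ is as required.
\end{proof}

Place two tiles with states $w,w'$ on cubes $c,c'$ of the grid which have a common face $f$. We glue them along $f$ if their headers agree at all vertices of $f$ and $(c,w)\sim_f(c',w')$. Here $\sim_f$ is the relation belonging to the type which these headers record for $f$. This is well defined by Lemma \ref{Honest} and Lemma \ref{Induction}(2). By Lemma \ref{Induction}(1) it is an equivalence relation on the faces of tiles, compatible with passing to smaller faces. Let $X$ be the resulting finite cube complex. It is nonempty, since a state with $a_{\alpha(v)}=H_j(v)$ can always be chosen. The residues contained in the headers give a combinatorial map $X\to\R^n/2\Z^n$.

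\begin{lemma}\label{Chart}
Let $y$ be an honest vertex of $Y_k$. Passing from cubes to their tiles is an isomorphism from the open star of $y$ onto the open star of a vertex of $X$.
\end{lemma}

\begin{proof}
Let $y$ be the vertex over $v$ of the cube $(c,w)$. All cubes at $y$ give tiles with the header $H_k(v)$ at $v$, and these are glued at $v$. Conversely, let a tile with state $w'$, placed on $c'\ni v$, be glued to them at $v$. Then its header at $v$ is $H_k(v)$ and $(c',w')\sim_v(c,w)$. So $(c',w')$ is a cube at $y$, and the given tile is its tile. Finally, two cubes at $y$ are glued along a face $f\ni v$ if and only if their tiles are. Indeed, $H_k(v)$ records the type of $f$ in $P_k$, and the condition on the headers follows from $\sim_f$ by Lemma \ref{Induction}(3).
\end{proof}

By Lemma \ref{Honest} every vertex of $X$ arises in this way. Hence $X$ is nonpositively curved.

If $(c,w)$ is honest at $v$, then the cube $(c_v,\sigma_{c,v}(w))$ of $Y_{k+1}$ is honest at all vertices. The header $H_k(v)$ determines $\sigma_{c,v}$. So the tile of the new cube depends only on the tile of $(c,w)$ and on the corner $v$. By Lemma \ref{Chart} and relation (b), this assignment respects all gluings. It defines a combinatorial map $\sigma:X'\to X$ over the doubling map.

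We verify (S1). Represent a cell of $X$ by a face $y$, lying over $f$, of a cube of $Y_k$ which is honest at all vertices. Let $x\in Y_{k+1}$ be the image of the center of $y$. Then $x$ is honest, and so are all vertices of the cells $gy$, $g\in G_f$. These cells are not related by $\sim_f$, so they give distinct cells of $X$. By Lemma \ref{Chart}, formula \eqref{Link} and the description of the maps on links carry over to $X$.

It remains to exclude further preimages. Suppose that the tile of a cube $(c_v,\sigma_{c,v}(w))$ at $x$ is the image of a corner of some tile with state $w'$. The position of $o(c_v)$ in $c_v$ shows which corner this is. The header at this corner is stored at the pointer of the image, so it equals $H_k(v)$. Therefore $\sigma_{c,v}(w')=\sigma_{c,v}(w)$, that is, $w'\in A_vw$. Thus the tile is that of $(c,w')$, whose face over $f$ is one of the $gy$.

For (S2), represent a tile as in Lemma \ref{Honest}. If $(c_v,w)$ is valid, then $w=\sigma_{c,v}(\bar w)$ with $h_{c,v}(\bar w)=H_j(v)$. So $(c,\bar w)$ defines a tile, and the given tile lies in the image of $\sigma$. If $(c_v,w)$ is invalid, its component in $Y_{j+1}$ is CAT(0) of diameter at most $2n$. The entry $a_{\alpha(v)}$ is constant on this component, so all its vertices are honest. By Lemma \ref{Chart} it covers a component of $X$. This proves Theorem \ref{Existence}. \qed

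\subsection{Proof of Proposition \ref{Chambers}.}
The case $k=0$ is trivial. We first treat $k=1$. By (S1), the chambers through a vertex correspond to the elements of a group $G_f$. An odd edge $(S,G_Sg)$ at this vertex lies exactly in the chambers belonging to the coset $G_Sg$. Every other edge at the vertex lies in all of them.

A \emph{fork} is a pair of odd edges at a vertex which do not span a square. If a fork lies in a chamber $C$, its edges belong to opposite facets $S,S'$ of $f$. Since $G_S\cap G_{S'}$ is trivial,
\begin{equation}\label{Unique}
\text{a fork lies in at most one chamber.}
\end{equation}
Together with \eqref{Helly} this shows:
\begin{equation}\label{Spread}
\text{an edge spanning squares with both edges of a fork in $C$ lies in $C$.}
\end{equation}

\begin{lemma}\label{Fork}
A convex subcomplex $B\subset Z$ of diameter greater than $2n$ contains a fork.
\end{lemma}

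\begin{proof}
Orient every edge away from the endpoint at which it is odd. Directed paths have length at most $n$, and opposite edges of a square are oriented in the same way. If $B$ contains no fork, then any two edges of $B$ leaving a vertex span a square of $B$. By induction on the number of odd coordinates, all maximal directed paths in $B$ from a given vertex then end at the same vertex. Adjacent vertices lead to the same end. So all vertices of $B$ are within distance $n$ of one vertex.
\end{proof}

\begin{lemma}\label{Product}
Let $B_1\times B_2\subset Z$ be a convex product subcomplex whose factors have diameter greater than $2n$. Then it lies in a chamber.
\end{lemma}

\begin{proof}
By (S2), $Z$ is covered by chambers. The two factors use disjoint sets of directions. By Lemma \ref{Fork} there is therefore a vertex $(b_1,b_2)$ with a fork in each factor. The four edges form a $4$-cycle in $L_f$. By (G2), three consecutive cosets of this cycle have a common element. So one of the forks, say the one in $B_1$, lies in a chamber $C$.

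By \eqref{Spread}, every edge of $\{b_1\}\times B_2$ at $(b_1,b_2)$ lies in $C$. By convexity, so does the parallel fork at the other end of this edge. Continuing, we get $\{b_1\}\times B_2\subset C$. Now the second fork lies in $C$, and the same argument gives $B_1\times\{b_2\}\subset C$. The lemma follows by convexity.
\end{proof}

To prove (C2), suppose that $H$ misses $C$. Choose a hyperplane $H'$ whose carrier meets $C$ and which equals $H$ or separates $H$ from $C$. All members of the large set cross $H'$. By the Helly property they cross the intersection of $C$ with the carrier of $H'$. This intersection thus contains a fork. By \eqref{Spread}, the edge dual to $H'$ at its vertex lies in $C$, a contradiction.

For (C1), let a large set cross the chambers $C$ and $C'$. By (C2) no hyperplane separates them. So $C\cap C'$ is nonempty and is crossed by the large set. It contains a fork, and $C=C'$ by \eqref{Unique}.

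For (C3), note that more than $4n$ members of $\cA$ have the same direction. They are disjoint and aligned, hence nested. Let $H,H'$ be the two outermost ones. The bridge between $H$ and $H'$ is a convex product subcomplex, whose factors are crossed by the hyperplanes separating $H$ from $H'$ and by the hyperplanes crossing both, respectively \cite[Lemma 2.18]{CFI}. By Lemma \ref{Product} it lies in a chamber. This chamber is crossed by $\cB$, and by (C2) also by $\cA$.

Now let $k\geq2$. In each of the three statements, the case $k=1$ shows that all hyperplanes involved cross a single chamber $C_1$ of level $1$, which is the ancestor of the given chambers. Write $C_1=Z_1'$. Every hyperplane of $C_1$ is one of the two which run parallel and next to a hyperplane of $Z_1$. Under this correspondence, two hyperplanes cross in $Z$ if and only if their images cross in $Z_1$, and a hyperplane crosses a subcomplex of $Z_1$ if and only if its image does.

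Aligned sets remain aligned. Indeed, two vertices of $C_1$ are the centers of two cubes of $Z_1$. In each of these cubes choose a vertex as far as possible from the other center. These two vertices are separated by the images of all hyperplanes which separate the centers. So a large set for $k$ yields a large set for $k-1$ in $Z_1$, and the proposition follows by induction. \qed

\subsection{Proof of Theorem \ref{Hyperbolic}.}
We use the following criterion \cite[Proposition 3.1]{Bowditch}. Suppose that to all vertices $x,y$ of a connected graph there is assigned a connected subgraph $\cL(x,y)$ containing them, such that for some constant $h$:
\begin{enumerate}
\item[(B1)] $\cL(x,y)$ has diameter at most $h$ if $x$ and $y$ are equal or adjacent;
\item[(B2)] $\cL(x,y)$ lies in the $h$-neighborhood of $\cL(x,z)\cup\cL(z,y)$ for all $x,y,z$.
\end{enumerate}
Then the graph is hyperbolic, and $\cL(x,y)$ is at bounded Hausdorff distance from every geodesic joining $x$ to $y$. Both constants depend only on $h$.

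Fix a vertex space $Z$. Let $\Gamma_Z$ be the subgraph of $\Gamma$ spanned by the points which some power of $\tilde\sigma$ maps to a vertex of $Z$. Its vertices are the pairs $(C,p)$, where $C$ is a chamber in $Z$ of some level $k\geq0$ and $p\in C$ is a vertex of $Z$. The vertex $(C,p)$ is joined to $(C,q)$ if $d_1(p,q)\leq2^k$, and to $(C^-,p)$, where $C^-$ is the parent of $C$. As $Z$ runs through a sequence of parents, the connected graphs $\Gamma_Z$ increase and exhaust $\Gamma$. By the four-point condition, $\Gamma$ is hyperbolic once the $\Gamma_Z$ are uniformly hyperbolic.

Put $N_k=2^{k+3}D$. We call two vertices \emph{close} if their distance is bounded by a constant depending only on $n$. Clearly $(C,p)$ and $(C',p')$ are close if, for some $j\geq 0$,
\begin{equation}\label{Close}
\begin{gathered}
\text{$C$ and $C'$ have levels in $[j,j+4]$ and the same ancestor of level $j$,}\\
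\text{and }d_1(p,p')\leq N_{j+4}.
\end{gathered}
\end{equation}

For every vertex $x=(C,p)$ of $\Gamma_Z$ attach a ray to $Z$ at $p$, and add this ray to $C$ and to all its ancestors. This gives a CAT(0) cube complex $Z^+$ with convex chambers. Proposition \ref{Chambers} remains true in $Z^+$, because the new hyperplanes cross no other hyperplane and at most one chamber of each level. We also note the following consequence of (C2).
\begin{enumerate}
\item[(C4)] If all hyperplanes of a combinatorial geodesic of length greater than $2^kD$ cross a chamber $C$ of level $k$, then the geodesic lies in $C$.
\end{enumerate}
Indeed, a hyperplane separating one of its vertices from $C$ would separate the whole geodesic from $C$. It would then cross all hyperplanes of the geodesic, and hence $C$.

For $x\neq y$, a \emph{line from $x$ to $y$} is a combinatorial geodesic $\gamma:\Z\to Z^+$ from the end of the ray of $x$ to the end of the ray of $y$. Its \emph{$k$-th window} at time $t$ is $\gamma[t-N_k,t+N_k]$. The \emph{height} of $\gamma$ at $t$ is the largest $k$ such that the $k$-th window lies in a chamber $C$ of level $k$. The height is finite, since large windows meet the rays, and $C$ is unique by (C1). Define the \emph{lift}
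\[
 \hat\gamma(t)=(C,\gamma(t))\in\Gamma_Z ,
\]
where a point on a ray is replaced by the base point of the ray. These lifts are modelled on the paths through combinatorial horoballs in \cite{GM}.

We have $\hat\gamma(t)=x$ for $t\ll0$ and $\hat\gamma(t)=y$ for $t\gg0$. The $(k-1)$-st window at $t\pm1$ lies in the $k$-th window at $t$. Hence consecutive heights differ by at most $1$, and consecutive points of $\hat\gamma$ are close by \eqref{Close}. For every pair $x\neq y$ choose a line $\gamma$, and let $\cL(x,y)$ be obtained by joining consecutive points of $\hat\gamma$ by geodesics. Put $\cL(x,x)=\{x\}$.

If $x=(C,p)$ and $y=(C,q)$ are adjacent and $C$ has level $k$, then $\gamma\subset C$ and every $(k+1)$-st window contains an edge of a ray. So the height is constantly $k$. If $x=(C,p)$ and $y=(C^-,p)$, then $\hat\gamma$ takes only the values $x$ and $y$. This proves (B1).

\begin{lemma}\label{Bigon}
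Let $\gamma,\gamma'$ be lines from $x$ to $y$, parametrized so that they agree on the rays. Then $\hat\gamma(t)$ and $\hat\gamma'(t)$ are close for all $t$.
\end{lemma}

\begin{proof}
The two lines cross the same hyperplanes. Two hyperplanes which they cross in opposite orders cross each other. Let $\hat\gamma(t)=(C,\gamma(t))$ have height $k$. Put $N=N_k$, and let $\cW$ be the set of the $2N$ hyperplanes of the $k$-th window of $\gamma$ at $t$.

We claim that every hyperplane $H$ of $\gamma'[t-N/2,t+N/2]$ crosses $C$. We may assume $H\notin\cW$ and, by symmetry, that $\gamma$ crosses $H$ after time $t+N$. Let $\cE$ be the set of hyperplanes crossed by $\gamma$ before $t+N$ and by $\gamma'$ after $t+N/2$. Counting gives $|\cE|\geq N/2$, and all members of $\cE$ cross $H$. If $|\cE\cap\cW|\geq N/4$, the claim follows from (C2). Otherwise $\cW\setminus\cE$ is large. Every member of $\cE\setminus\cW$ precedes all of $\cW\setminus\cE$ on $\gamma$ and follows it on $\gamma'$, and so crosses $C$ by (C2). Then all of $\cE$ crosses $C$, and (C2) again gives the claim.

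If $k\geq1$, then (C4) shows that the $(k-1)$-st window of $\gamma'$ at $t$ lies in $C$. Exchanging the two lines, we see that their heights at $t$ differ by at most $1$. Moreover, their chambers have the same ancestor of level $\max\{k-1,0\}$.

Let $\cA$ be the set of hyperplanes crossed by $\gamma$ before $t$ and by $\gamma'$ after $t$, and define $\cB$ by exchanging the lines. Then $|\cA|=|\cB|=d_1(\gamma(t),\gamma'(t))/2$. Suppose that this number is at least $4N$. By (C3), $\cA\cup\cB$ crosses a chamber $C'$ of level $k+1$. At least $2N$ members of $\cA$ are crossed by $\gamma$ before $t-2N$. A hyperplane of $\gamma[t-2N,t]$ which is not in $\cA$ crosses all of these, and hence crosses $C'$. In the same way, using $\cB$, all hyperplanes of $\gamma[t,t+2N]$ cross $C'$. By (C4) the height of $\gamma$ at $t$ exceeds $k$, a contradiction. So $d_1(\gamma(t),\gamma'(t))<N_{k+3}$, and \eqref{Close} applies.
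\end{proof}

We turn to (B2), where we may assume that $x,y,z$ are distinct. Let $o$ be the median of the base points of their rays. Choose geodesic rays $\ell_x,\ell_y,\ell_z$ from $o$ to the three ends. Any two of them form a line. By Lemma \ref{Bigon} it suffices to consider these lines $\gamma_{xy},\gamma_{xz},\gamma_{zy}$.

Let $p$ be a vertex of $\gamma_{xy}$, say on $\ell_x$ at distance $s$ from $o$. Let $k$ be the height and $C$ the chamber of $\gamma_{xy}$ at $p$. If $s\geq N_{k+1}$, then the $(k+1)$-st window at $p$ lies in $\ell_x$, and $\gamma_{xz}$ has the same lift at $p$.

So let $s<N_{k+1}$. Let $p'\in\ell_x$ have distance $s+N_k/2$ from $o$. The segment of $\ell_x$ of radius $N_k/2$ about $p'$ lies in $C$. So the height of $\gamma_{xz}$ at $p'$ is at least $k-1$, and its chamber has the same ancestor of level $\max\{k-1,0\}$ as $C$. If this height is at most $k+3$, the two lifts are close by \eqref{Close}.

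Otherwise the initial segments of length $N_{k+2}$ of $\ell_x$ and $\ell_z$ lie in one chamber $C^+$ of level $k+1$. By (C1) its parent is $C$. Let $p''\in\ell_z$ have distance $s$ from $o$. The windows of $\gamma_{zy}$ at $p''$ and of $\gamma_{xy}$ at $p$ contain the same part of $\ell_y$. Hence the $k$-th window at $p''$ lies in $C$. If the $(k+1)$-st window at $p''$ were contained in a chamber of level $k+1$, this chamber would be $C^+$ by (C1). Then the $(k+1)$-st window at $p$ would lie in $C^+$ as well, which is impossible. Therefore the lift of $\gamma_{zy}$ at $p''$ is $(C,p'')$, and it is close to $(C,p)$. This proves (B2). Hence $\Gamma$ is hyperbolic.

Finally let $x,y\in\Gamma_E$. For $Z$ far enough along the sequence of parents, their distances in $\Gamma$ and in $\Gamma_Z$ agree. The lifted flats all map onto one convex subcomplex $\Pi\subset Z$, and their vertex spaces form a nested sequence of chambers $C_k\supset\Pi$. Choose a line from $x$ to $y$ whose part in $Z$ lies in $\Pi$. Each of its windows contains an edge of a ray or lies in $\Pi$. By the definition of $Z^+$ and by (C1), its lift uses only the chambers $C_k$, and so lies in $\Gamma_E$. By Lemma \ref{Bigon} and the criterion, $\Gamma_E$ is quasiconvex.

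Moreover, a path in $\Gamma$ of length $s$ from $x$ to $y$ can be pushed into a single vertex space by at most $s$ applications of $\tilde\sigma$ to each of its points. There the images of $x$ and $y$ have $d_1$-distance at most $2^ss$ and lie in one of the lifted flats, which is convex. So the distance of $x$ and $y$ in $\Gamma_E$ is at most $2s+2^ss$. Now replace the vertices of a geodesic of $\Gamma$ with endpoints in $\Gamma_E$ by nearby vertices of $\Gamma_E$. By the last bound, consecutive ones have bounded distance in $\Gamma_E$. Hence $\Gamma_E$ is quasi-isometrically embedded. \qed

\end{document}
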